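# The corotating vortex pair ends in a right-angle contact

Claude

*Autonomous unpublished manuscript*

**Abstract.** We continue the branch of equal corotating Euler vortex patches from two point vortices and determine how it ends. The gap between the patches tends to zero. Along subsequences the patches converge to a rotating pair that touches only at the centre of rotation, has a 90° corner there, and is analytic elsewhere. This proves the corotating case of the Overman conjecture, with convergence understood along subsequences.

## 1. Known results and the new theorem

Write $z=x+iy$. Let $D\subset\{x>0\}$ be a bounded domain, symmetric about the real axis, and put $\mathcal D=D\cup(-D)$. We call $(D,\Omega)$ a *pair* if, for some constant $C$,
$$u(z)=-\frac1{2\pi}\int_{\mathcal D}\log|z-z'|\,dA'+\frac\Omega2|z|^2-C$$
vanishes on $\partial D$. The vorticity $1_{\mathcal D}$ then rotates rigidly with angular velocity $\Omega$, and $|\nabla u|$ is the fluid speed in the rotating frame. Dilations preserve pairs and do not change $\Omega$.

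A pair is *regular* if $\partial D$ is a $C^{3,1/2}$ Jordan curve in $\{x>0\}$ on which $\nabla u\ne0$, and $\Omega<1/2$. We write $D\cap\mathbb R=(a,b)$.

**Previous results.**

- Saffman and Szeto [SS] computed a family of pairs that ends in a touching state. Overman [O] analysed corners of limiting patches by formal asymptotics.
- Turkington [T] constructed concentrated pairs. Hmidi and Mateu [HM] constructed a local branch from two point vortices.
- García and Haziot [GH], following Hassainia, Masmoudi and Wheeler [HMW], continued this branch globally. They proved that the minimum of two quantities tends to zero: the gap, and the angular component of the boundary velocity. They do not decide which one, and they obtain no limiting solution. They state the right-angle contact as the Overman conjecture.
- Wang, Zhang and Zhou [WZZ] showed that singular points of Lipschitz rotating patches, if there are any, are right angles.
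- Huang, Tong and Zheng [HTZ] constructed single $m$-fold patches with right-angle corners for $m\ge12$. These are not known to be limits of a branch.
- Touching *counter-rotating* pairs were constructed in [CJS, HT].

To my knowledge, even the existence of a touching corotating pair was open.

**Theorem.** *The Hmidi–Mateu branch extends to a continuous curve $(D_s,\Omega_s)$, $0<s<\infty$, of regular pairs with analytic boundaries, with the following properties.*

1. *Each patch has the form $\{a<x<b,\ |y|<h(x)\}$. The function $x^2+h^2$ is convex, and $h$ increases on $[a,\frac{a+b}2]$.*
2. *$a(s)/b(s)\to0$ as $s\to\infty$. In particular, every ratio $a/b\in(0,1)$ occurs.*
3. *Dilate so that $b=1$. Every sequence $s_n\to\infty$ has a subsequence along which $h\to h_*$ uniformly, $u\to u_*$ in $C^1_{\rm loc}$, and $\Omega\to\Omega_*\in(0,\frac12)$. The limit is a pair with $h_*>0$ on $(0,1)$ and $h_*(0)=h_*(1)=0$. Away from the origin its boundary is analytic and has no stagnation point.*
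4. *The limiting patches meet at the origin in right angles. As $x\downarrow0$,*
$$h_*'(x)\to1,\qquad \frac{h_*(x)}x=1-\frac{\pi(1-4\Omega_*)+o(1)}{4\log(1/x)}.$$

Since $\nabla u_*(0)=0$, collision and stagnation occur together and at the same point.

Our curve comes from the same analytic continuation as in [GH]. We drop their side condition that the patch be star-shaped about its conformal centre, so their curve is an initial part of ours, possibly all of it. We do not prove that the limit is unique, and we do not treat counter-rotating pairs.

**Method.** We propagate two properties along the curve.

The first (§3) is that the exterior field is generated by a positive measure on the real axis, a "mother body" in the terminology of [G]. We prove this by continuing the boundary motion to complex time. Complex continuation of free boundaries was used for Stokes waves in [PT].

The second (§4) is that $u(\cdot,0)$ is steeper on the outer side of the patch than on the inner side. This excludes necks and outer corners. The proof combines reflection and sliding, in the spirit of [BN], with a count of nodal lines.

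## 2. The curve

Put $\gamma=1-2\Omega$, so that $-\Delta u=\gamma$ and $u>0$ in $D$. There are holomorphic functions $g$ and $F$ such that
$$2u_z=g(z)+\Omega\bar z\ \text{ outside }\mathcal D,\qquad 2u_z=F(z)-\tfrac\gamma2\bar z\ \text{ in }D.$$
Both commute with conjugation, and $g$ is odd.

The boundary is analytic wherever $\nabla u\neq0$ ([KNS]; see [HMW, GH]). So for a regular pair $F$ and $g$ continue across $\partial D$, and $2(F-g)=\bar z$ there.

The identities $\int_Du_x=0$ and $\int_{\mathcal D}\partial_z(z^nu)=0$ give
$$\Omega\int_Dx=\frac1{2\pi}\iint_{D\times D}\frac1{z+z'},\tag{1}$$
$$\Omega\int_{\mathcal D}z^n\bar z+2n\int_{\mathcal D}z^{n-1}u=\frac1{4\pi}\iint_{\mathcal D\times\mathcal D}\frac{z^n-z'^n}{z-z'}.\tag{2}$$
In particular $\Omega>0$.

### The equation

Let $D=1+\varepsilon E$ and $\partial E=\phi(\mathbb T)$, where $\phi(\zeta)=\zeta+\sum_{n\ge1}\phi_n\zeta^{-n}$ is a $C^{3,1/2}$ embedding with real coefficients. Define $\Omega$ by (1). Put $g_E(Z)=\frac1{2\pi}\int_E\frac{dA'}{Z'-Z}$ and
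$$\mathcal A=\frac{2\zeta}{\varepsilon}u_z(1+\varepsilon\phi)=\zeta\Big[g_E(\phi)-\frac\varepsilon{2\pi}\int_E\frac{dA'}{2+\varepsilon(\phi+Z')}+\frac\Omega\varepsilon(1+\varepsilon\bar\phi)\Big].$$
The equation for a pair is $\operatorname{Im}(\mathcal A\phi')=0$.

We use two facts from [HMW, §§2–3], the first of which is due to [LP]:

- The map $\phi\mapsto g_E\circ\phi$ is real-analytic from embeddings in $C^{k,1/2}$ to $C^{k,1/2}$, for each $k\ge1$.
- At the identity it equals $-1/(2\zeta)$, and its derivative in the directions $\zeta^{-n}$, $n\ge1$, vanishes.

It follows that $\mathcal A$ is analytic in $(\phi,\varepsilon)$, including at $\varepsilon=0$.

Let $\Pi$ remove the mode $\sin\theta$, where $\zeta=e^{i\theta}$, and set $\mathcal F=\Pi\operatorname{Im}(\mathcal A\phi')$. It takes values in the space $\mathcal Y$ of $C^{2,1/2}$ sine series with modes $n\geq2$.

The projection loses nothing. If $\mathcal F=0$, then $u=C_0+C_1\cos\theta$ on $\partial D$. By (1), $0=\oint u\,dy=C_1\pi\varepsilon(1-\phi_1)$. The area theorem gives $|\phi_1|<1$, so $C_1=0$.

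Let $\mathcal U$ be the open set where $\varepsilon>0$, $\phi$ is an embedding, $\overline D\subset\{x>0\}$, $\mathcal A\ne0$ and $\Omega<1/2$. At a zero of $\mathcal F$ in $\mathcal U$,
$$\mathcal F_\phi\chi=\Pi\big[\mathcal A\phi'\operatorname{Im}(\chi'/\phi')\big]+\text{a compact operator applied to }\chi.$$
The map $\chi\mapsto\operatorname{Im}(\chi'/\phi')$ is an isomorphism onto $\mathcal Y$, and $\mathcal A\phi'$ is real and nowhere zero. Hence $\mathcal F_\phi$ is Fredholm of index zero.

At $(\mathrm{id},0)$ we have $\mathcal F_\phi\chi=-\frac12\operatorname{Im}\chi'$, which is invertible. The implicit function theorem gives the *local curve*. It contains all solutions near $(\mathrm{id},0)$ with $\varepsilon>0$.

Let $K_j\subset\mathcal U$ be the set where $\varepsilon+\|\phi\|\le j$ and where $\varepsilon$, $\gamma$, $\inf_Dx$, $|\mathcal A|$ and the moduli of the difference quotients of $\phi$ are all at least $1/j$.

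**Lemma 1.** *Take a sequence of regular pairs with $\varepsilon$ bounded, and with $\inf_Dx$ and $\min|\mathcal A|$ bounded away from zero. Then a subsequence of the maps $\phi$ converges in $C^{3,1/2}$ to an embedding.*

*Proof.* The functions $\varepsilon^{-2}u(1+\varepsilon Z)$ are bounded in $C^{1,3/4}_{\rm loc}$, and their gradients are bounded below on $\partial E$. So the curves $\partial E$ are uniformly $C^{1,3/4}$. By the Kellogg–Warschawski theorem, a subsequence of the $\phi$ converges to an embedding in $C^{1,1/2}$.

If $\phi$ converges in $C^{k,1/2}$, so does $\mathcal A$. Since $\arg\phi'=-\arg\mathcal A$ modulo $\pi$, so does $\log\phi'$. Now iterate. ∎

We apply the Dancer–Buffoni–Toland theorem [BT] in the form [GH, Theorem A.2]. It requires an analytic map, a local curve issuing from $\partial\mathcal U$ on which $\mathcal F_\phi$ is invertible, Fredholm index zero at all zeros, and an exhaustion by closed bounded sets $K_j$ that meet the zero set compactly. We have checked all of these. Its conclusion is the following.

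**Proposition 2.** *The local curve extends to a continuous curve of regular pairs, $0<s<\infty$. For each $j$, this curve avoids both $K_j$ and the local curve for all large $s$.*

### Small patches

On the local curve $\Omega=\varepsilon^2/4+O(\varepsilon^6)$. Expanding $\mathcal F=0$ gives
$$\phi=\zeta+\tfrac{\varepsilon^2}4\zeta^{-1}-\tfrac{\varepsilon^3}{16}\zeta^{-2}+O(\varepsilon^4),\qquad g_E\circ\phi=-\tfrac1{2\zeta}+O(\varepsilon^4).$$
Hence $U(Z)=\varepsilon^{-2}u(1+\varepsilon Z)$ satisfies
$$2U_Z=\begin{cases}-\frac\gamma2\bar Z+\frac{\varepsilon^2}4Z-\frac{3\varepsilon^3}{32}Z^2+O(\varepsilon^4),&Z\in E,\\[3pt] \Omega\bar Z-\frac1{2Z}+\frac{\varepsilon^2}8(Z-Z^{-3})-\frac{\varepsilon^3}{32}(2Z^2-Z^{-4})+O(\varepsilon^4|Z|^3),&Z\notin E,\ |Z|\le\frac1\varepsilon.\end{cases}\tag{3}$$
The remainders may be differentiated twice on each side of $\partial E$.

## 3. A positive measure on the axis

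We say that a pair has property **(M)** if there is a positive even measure $\mu$ on $\mathbb R$ with
$$g(z)=\int\frac{d\mu(\xi)}{\xi-z}\quad\text{outside }\overline{\mathcal D}.$$
From now on we write $f(x)=u(x,0)$.

**Lemma 3.** *A regular pair with (M) has the following properties.*

*(a) $D=\{a<x<b,\ |y|<h(x)\}$, and $k=x^2+h^2$ is convex.*

*(b) $\operatorname{Im}F=-u_y-\frac\gamma2y\ge0$ in $D\cap\{y>0\}$.*

*(c) $yu_x-xu_y>0$ for $x,y>0$.*

*(d) There is a bounded function $m\ge0$ such that $u_y<0$ for $0<y<m(x)$ and $u_y>0$ for $y>m(x)$.*

*(e) $f''\ge\Omega$ on $(0,a)\cup(b,\infty)$. For $x\ge b$, $u_x(x,y)$ is strictly increasing in $y\ge0$.*

*Proof.* In the upper half-plane use the coordinates $x$ and $\varrho=|z|^2$. Outside $\mathcal D$, the function $u$ equals
$$-\frac12\int\log(\varrho-2x\xi+\xi^2)\,d\mu+\frac\Omega2\varrho-C,$$
which is strictly convex on $\{\varrho>x^2\}$. So the upper arc of $\partial D$ is part of the boundary of a convex set, and this set lies on the exterior side of the arc. The set contains the region between the arc and its chord. Therefore the arc lies below the chord and is the graph of a convex function $k$. This is (a).

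A tangent line to $k$ corresponds to a disc $B(p,\rho)\subset D$ with real centre. In this disc $u\ge\frac\gamma4(\rho^2-|z-p|^2)$. So $-u_y\ge\gamma y/2$ at the point of tangency, and the maximum principle gives (b).

Outside $\mathcal D$ we have
$$yu_x-xu_y=y\int\frac{\xi\,d\mu}{|z-\xi|^2},\quad \frac{u_y}y=\Omega-\int\frac{d\mu}{|z-\xi|^2},\quad u_x=\Omega x-\int\frac{(x-\xi)\,d\mu}{|z-\xi|^2}.\tag{4}$$
The first expression is positive for $x,y>0$ because $\mu$ is even. Since $yu_x-xu_y$ is harmonic in $D$ and vanishes on the real axis, (c) follows. The other two formulas, together with (b), give (d) and (e). ∎

**Proposition 4.** *Every pair on the curve has (M).*

*Proof.* Parametrize $\partial D$ by rescaled particle time:
$$\omega\,\partial_\theta z=-i(u_x+iu_y),\qquad z(0)=b,$$
where $\omega>0$ is chosen so that the period is $2\pi$. Continue $z(\theta)$ and $S(\theta)=\overline{z(\theta)}$ holomorphically in $\tau=\theta+it$. They satisfy
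$$\omega\,\partial_tz=g(S)+\Omega z,\qquad \omega\,\partial_tS=\tfrac\gamma2S-F(z),\qquad S=2(F-g)(z).\tag{5}$$
For small $t>0$, the point $z$ is inside $D$ and $S$ is outside.

Put $y=\operatorname{Im}z$ and $\eta=-\operatorname{Im}S$. Both are odd in $\theta$, so $\hat y=y/\sin\theta$ and $\hat\eta=\eta/\sin\theta$ are smooth. They are equal and positive at $t=0$. Consider the following property.

> **(T)** There is a continuous $t_*(\theta)>0$ such that $(z,S)$ continues to a neighbourhood of $T=\{0\le t\le t_*(\theta)\}$ and $\hat y>0$ for $t<t_*$. At $t=t_*$ we have $\hat y=0$, $\partial_t\hat y<0$ and $\hat\eta>0$.

**Step 1: (T) implies (M).** Let $T^+=\{0<\theta<\pi,\ 0<t<t_*\}$. The map $z$ sends the bottom of $T^+$ to the upper arc of $\partial D$, and the rest of $\partial T^+$ into $\mathbb R$. By the argument principle it maps $T^+$ conformally onto $D\cap\{y>0\}$.

The formula $g=F-S/2$ and symmetry therefore continue $g$ to a bounded holomorphic function in the upper half-plane. Its imaginary part has nonnegative boundary values, because $\eta\geq0$ on $\partial T^+$. Also $g=O(1/z)$ at infinity. The Herglotz representation gives (M).

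**Step 2: small patches have (T).** By (3), $F=\gamma/2+O(\varepsilon^3)$ in $D$, and $z=1+\varepsilon e^{i\theta}+O(\varepsilon^3)$ at $t=0$. Put $r=\varepsilon e^{\gamma t/2\omega}$. The second equation in (5) gives
$$S=1+re^{-i\theta}(1+O(\varepsilon^2)).$$
While $r$ is bounded and $S$ stays away from $-1$,
$$g(S)=-\tfrac{\varepsilon^2}2\Big(\frac1{S-1}+\frac1{S+1}\Big)+O(\varepsilon^4/r).$$
The first equation in (5) then gives
$$z=1+\varepsilon^2\Big[\frac{e^{i\theta}}r+\frac12\log\Big(1+\frac r2e^{-i\theta}\Big)\Big]+O(\varepsilon^3).$$
In particular $z$ does stay in $D$. These expansions may be differentiated, by $C^1$ dependence for small $t$ and by Cauchy's estimates afterwards. Thus $\hat\eta>0$ and
$$\varepsilon^{-2}\hat y=\frac1r-\int_0^r\frac{d\rho}{|2+\rho e^{i\theta}|^2}+O(\varepsilon).$$
The main term has negative $r$-derivative and exactly one zero. When $\theta=\pi$ this zero lies in $(0,2)$, so $S$ does stay away from $-1$. This proves (T).

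**Step 3: (M) implies (T).** Let $\mu_+$ be the part of $\mu$ on $(0,\infty)$, and let $[\alpha,\beta]\subset(a,b)$ be the convex hull of its support. Then $g$ is holomorphic on $O=\mathbb C\setminus\pm[\alpha,\beta]$.

Contour integration gives $\int_D\varphi=2\pi\int\varphi\,d\mu_+$ for $\varphi$ holomorphic near $\overline D$. We apply this to (1), using the inequality $\frac4{\xi+\xi'}\le\frac{\xi}{\xi'^2}+\frac{\xi'}{\xi^2}$. The result is $\Omega\le\frac12\int\xi^{-2}d\mu_+$. Hence
$$g(x)=\int\frac{2x\,d\mu_+}{\xi^2-x^2}\ge4\Omega x\qquad(0<x<\alpha).\tag{6}$$

The differential system in (5) is regular for $(z,S)\in\overline D\times O$. For fixed $\theta$, follow it as long as $\hat y>0$ and $z\in O$. The point $z$ cannot return to $\partial D$: there $S=\bar z$, so $\omega\partial_tz=u_x+iu_y$ points inwards. Taking imaginary parts in (5),
$$\omega\,\partial_t\eta=\tfrac\gamma2\eta+\operatorname{Im}F(z),\qquad\omega\,\partial_ty=\Omega y-\eta\int\frac{d\mu}{|S-\xi|^2}.$$
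Divide by $\sin\theta$ and use Lemma 3(b). We find that $\hat\eta$ grows at least exponentially, and that $\partial_t\hat y<0$ at a first zero of $\hat y$. It remains to show that such a zero is reached at a regular point of the system.

- *Case $0<\theta<\pi$.* The point $S$ stays in the lower half-plane. If $y$ stayed positive, then $g(S)\to0$, so eventually $\omega\partial_t\operatorname{Re}z\ge\Omega a/2$. This is impossible. At the first zero of $y$ we have $z\ne a,b$, since $\eta>0$.
- *Case $\theta=0$.* Here $\hat y=-\partial_tz$ and $\hat\eta=\partial_tS$. So $z$ decreases and $S\ge b$ increases. The motion ends in finite time, as in the first case.
- *Case $\theta=\pi$.* Here $\hat y=\partial_tz$ and $\hat\eta=-\partial_tS$. So $z$ increases and $S$ decreases. By (6) and the oddness of $g$, the derivative $\partial_tz$ would turn negative before $z+S$ reached zero. Hence
$$|S|<z\le\alpha\quad\text{for }t>0,\tag{7}$$
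up to and including the final time. That time is finite because $S$ is bounded.

In the last two cases the motion ends with $\partial_tz=0$. Otherwise $z$ would reach $\beta$ or $\alpha$ with nonzero derivative. Then $g=F-S/2$ would be holomorphic at a point of $\operatorname{supp}\mu$, which is impossible.

The implicit function theorem now gives a continuous $t_*$, and (T) follows. We record two further facts. First, $z$ is injective on $\{0\le t<t_*\}$, with $\theta$ taken modulo $2\pi$. Second, the harmonic function $\partial_ty$ is nonpositive on $\partial T^+$, hence negative inside. Therefore
$$\eta(\theta,t')\ge y(\theta,0)>y(\theta,t)\qquad(0<\theta<\pi,\ \ 0\le t'\le t_*,\ \ 0<t\le t_*).\tag{8}$$

**Step 4: continuation.** Property (M) is closed along the curve, by weak compactness of measures. To show that it is open, suppose it holds at $s$ and let $s_n\to s$.

Call $\tau\in T$ *good* if, for large $n$, the functions $(z_n,S_n)$ continue to a fixed neighbourhood in $\{t\ge0\}$ of the vertical segment below $\tau$ and converge there to $(z,S)$. The set $G$ of good points is relatively open. It contains a strip $\{t\le t_0\}$, on which the convergence is $C^1$, because $F_n$ and $g_n$ converge in $C^2$ up to the boundary.

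Since $z$ is injective, the formula $g_n=F_n-\frac12S_n\circ z_n^{-1}$ continues $g_n$ to any given compact subset of the open set
$$O_G=(\mathbb C\setminus\mathcal D)\cup\pm z(G\cap\{t<t_*\}),$$
and $g_n\to g$ there. By continuous dependence in (5), a point $\tau$ is good whenever $S$ maps the segment below $\tau$ into $O_G$.

Suppose the compact set $T\setminus G$ is nonempty, and let $y^*$ be the maximum of $|y|$ on it. Then $O_G\supset\{|\operatorname{Im}z|>y^*\}$. By (8), the maximum is not attained at a point with $\theta\notin\pi\mathbb Z$. So $y^*=0$, and all bad points have $\theta\in\pi\mathbb Z$.

There are none with $\theta=0$, since $S\ge b$ there. If $\tau$ is the lowest bad point with $\theta=\pi$, then $O_G$ contains $(-z(\tau),z(\tau))$. By (7), $\tau$ is good after all.

Thus $G=T$. The conditions in (T) are stable under this convergence, so (T) and (M) hold at $s_n$ for large $n$. With Steps 1 and 2, this proves the proposition. ∎

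## 4. The outer side is steeper

### A reflection lemma

In Lemma 5 and Corollary 6 the pair need not be regular, and $a=0$ is allowed. We assume only that $0<\Omega<1/2$, that (a)–(e) hold, and that $\lambda$ is a number with
$$b/2\le\lambda<b,\qquad u_x\ge0\ \text{ for }0\le x\le\lambda.$$
Put
$$\Sigma=(0,\lambda)\times(0,\infty),\qquad u^\lambda(x,y)=u(2\lambda-x,y),\qquad w=u^\lambda-u.$$
Define two subsets of $\partial\Sigma\cup\{\infty\}$:
$$\Gamma_-=\{(x,0):w<0\}\cup\{(0,y):w<0,\ u_x(2\lambda,y)<0\},$$
$$\Gamma_+=\{(x,0):w>0\}\cup\{(0,y):w>0,\ u_x(2\lambda,y)>0\}\cup\{\infty\}.$$

**Lemma 5.** *The closure of every component of $\Sigma\cap\{\pm w>0\}$ meets $\Gamma_\pm$.*

*Proof.* For $0\le x<\lambda$, choose $y'>y$ with $x^2+y'^2=(2\lambda-x)^2+y^2$. By (c), $u^\lambda(x,y)>u(x,y')$. With (d) this gives
$$u^\lambda(x,y)>u(x,m(x))\ \text{ for all }y\geq 0,\qquad w(x,y)>0\ \text{ for }y\ge m(x).\tag{9}$$

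Suppose a component $N$ violates the lemma. Then $N$ is bounded. The set $N'=\overline N\cap\{w\ne0\}$ consists of $N$ and possibly some points $(0,y)$ with $y>0$. Let $P$ be the larger and $Q$ the smaller of $u,u^\lambda$ on $N$.

We claim that for each $(x,y)\in N'$ there is $\delta>0$ such that
$$P(x,y+\delta)=Q(x,y),\qquad P_y(x,\cdot)<0\ \text{ on }(0,y+\delta].$$
If $P=u$, this follows from (9) and (d).

If $P=u^\lambda$, let $y_1>y$ be the first zero of $w(x,\cdot)$. It exists because $N$ is bounded, and $y_1<m(x)$ by (9). At $(x,y_1)$ we have $u^\lambda_y\le u_y<0$. By (d), both functions decrease on $(0,y_1]$. So $\delta$ exists, and in this case $(x,y+\delta)\in N'$.

The function $\delta$ is bounded and continuous on $N'$. It tends to zero at $\overline N\setminus N'$, since $P$ is not constant on any vertical segment. So it attains a maximum $\delta_0$ at some $z_0\in N'$. Near $z_0$ in $\overline\Sigma$, the function
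$$V=Q-P(\cdot+i\delta_0)$$
is nonnegative, and $V(z_0)=0$. We show that $V\equiv0$ near $z_0$.

*Suppose $z_0=(0,y_0)$.* Then $V$ is harmonic near $z_0$. The derivative $V_x(z_0)$ equals $-u_x(2\lambda,y_0)$ if $P=u$, and $u_x(2\lambda,y_0+\delta_0)$ if $P=u^\lambda$. In both cases it is nonpositive, because $N'$ misses $\Gamma_\pm$. Hopf's lemma gives $V\equiv0$ near $z_0$.

*Suppose $z_0\in N$.* Then $\nabla V(z_0)=0$. Consider the two points at which $u$ is evaluated in $V(z_0)$. Both have $u_y<0$. The left one has $x<b$, and the right one has $u_x\le0$ because the left one has $u_x\geq0$.

Near each of these points, $D=\{u>0\}$. For $a<x<b$ this follows from (b) and (d). For other $x$, (e) gives $f(x)\le0$, so $u<0$ at the point by (d). Therefore
$$-\Delta V=1_{\{Q>0\}}-1_{\{P(\cdot+i\delta_0)>0\}}\ge0,$$
and again $V\equiv0$ near $z_0$.

Since $N'$ is connected, $\delta\equiv\delta_0$. This contradicts $\delta\to0$ at $\overline N\setminus N'$. ∎

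**Corollary 6.** *If $w(x,0)\ge0$ on $[0,\lambda]$ and $w(0,0)=0$, then $f'(2\lambda)<0$.*

*Proof.* Suppose not. Then (e) gives $\Gamma_-=\emptyset$, so $w\ge0$ in the strip $0<x<\lambda$.

Since $f(2\lambda)=f(0)\le0$, convexity gives $f\le0$ on $[b,2\lambda]$. If $z\in D$ lies in the strip, then $u^\lambda>0$ on the vertical segment from the real axis to $z$. So the mirror image of $z$ lies in $D$.

Hence $w$ is superharmonic in the strip. It is not identically zero, by (9). Hopf's lemma gives $-f'(2\lambda)=w_x(0,0)>0$, a contradiction. ∎

### Propagation

For a pair on the curve, (e) shows that $f'$ has exactly one zero $d$ in $(b,\infty)$. We say that the pair has property **(R)** if there is $c\in(a,b)$ such that:

- **(R1)** $f'(c)=0$, $f''(c)<0$ and $f'''(c)<0$.
- **(R2)** $f'<0$ on $(c,d)$, and $u_x>0$ on $((0,c]\times\mathbb R)\setminus\{(c,0)\}$.
- **(R3)** $f(d)<f(0)$, and $f'(x_1)+f'(x_2)<0$ whenever $0\le x_1<c<x_2<d$ and $f(x_1)=f(x_2)$.

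Regard $x_2$ as a function of $x_1$. By (R3), the midpoint $\Lambda(x_1)=\frac12(x_1+x_2)$ increases on $[0,c]$. In particular
$$b/2<\Lambda(0)<\Lambda(a)=\tfrac12(a+b)<\Lambda(c)=c.\tag{10}$$

**Proposition 7.** *Every pair on the curve has (R).*

*Proof.* If $a\le x_1<x_2\le b$ and $f(x_1)=f(x_2)$, integration by parts gives
$$f'(x_2)^2-f'(x_1)^2=-2\int_{x_1}^{x_2}f'''\,\big(f-f(x_1)\big)\,dx.\tag{11}$$

**Step 1: small patches.** By (3), $c=1+O(\varepsilon^5)$ and (R1) holds. Recentring $Z=X+iY$ at $c$ leaves (3) unchanged. Fix a small $\sigma>0$ and let $\varepsilon\ll\sigma$.

First consider $|Z|\le\sigma/\varepsilon$. For $X\le0$, (3) and $U_X(0)=0$ give
$$U_X\ge c_0\Big(\frac{|X|}{1+|Z|^2}+\varepsilon^3Y^2\Big)$$
with an absolute $c_0>0$. They also give $U_X(X,0)<0$ for $X>0$.

On $[a,b]$ we have $f'''<0$, so (11) gives the slope inequality in (R3) for points of $[a,b]$. For exterior points with $U(-X_1)=U(X_2)$, (3) gives
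$$X_2-X_1=-\tfrac{\varepsilon^3}{24}(2X_1^4+X_1^{-2})(1+O(\sigma)),$$
and then
$$U_X(-X_1)+U_X(X_2)=-\tfrac{\varepsilon^3}{24}(4X_1^2-X_1^{-4})(1+O(\sigma))<0.$$

Away from $z=\pm1$, the function $\varepsilon^{-2}u$ converges smoothly, up to additive constants, to
$$u_0=\tfrac18|z|^2-\tfrac12\log|z^2-1|.$$
For $0\le x\le1$ and $z\ne1$,
$$\frac{\partial_xu_0}x=\frac14-\frac{|z|^2-1}{(|z|^2-1)^2+4y^2}>0.$$
On the real axis, $u_0'<0$ on $(1,\sqrt5)$, and $u_0(\sqrt5)=\frac58-\log2<0=u_0(0)$. Moreover $u_0''-2u_0'^2=(10-x^2)/8$, that is,
$$\frac{d}{du_0}\big(e^{-4u_0}u_0'^2\big)=\tfrac14(10-x^2)e^{-4u_0}.$$
The quantity $e^{-4u_0}u_0'^2$ has the same limit on both sides of $x=1$. Integrating from there shows that, at equal levels, $u_0'^2$ is larger on the right. This completes (R) for small $\varepsilon$.

**Step 2: (R) is open.** Near $(c,0)$ we have $u_{xx}<0$ and $u_{xyy}=-u_{xxx}>0$. These inequalities and (11) preserve (R2) and (R3) near $c$. On the imaginary axis, $u_{xx}>0$ by Hopf's lemma. As $|y|\to\infty$, $u_x/x\to\Omega$ uniformly for $0<x\le b$. The remaining conditions are strict inequalities on compact sets.

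**Step 3: (R) is closed.** Take a pair on the curve that is a limit of pairs with (R), and let $c$ be a limit of their maximum points. Then $a<c<b$, and the weak forms of the inequalities hold.

In the strip $0<x<c$, the function $1_D$ is nondecreasing in $x$. So $u_x$ is superharmonic there, and hence positive. By piecewise analyticity, $f$ is strictly decreasing on $[c,d]$. Thus $x_2(x_1)$ and $\Lambda$ are defined, and $\Lambda$ is nondecreasing. The weak slope inequality gives $f'<0$ on $(c,b]$.

Corollary 6 with $\lambda=\Lambda(0)$ gives $f'(x_2(0))<0$. So $f(d)<f(0)$, and (R3) holds at $x_1=0$.

Now fix $x_1\in(0,c]$ and put $\lambda=\Lambda(x_1)$. Since $\Lambda$ is nondecreasing, $w(x,0)\ge0$ on $[x_1,\lambda]$, and $w(x,0)\le0$ on $[\max(0,2\lambda-d),x_1]$. On the rest of the boundary:

- If $2\lambda<d$, then by (e) the function $u_x(2\lambda,\cdot)$ changes sign exactly once, from negative to positive.
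- If $2\lambda\ge d$, then $u_x(2\lambda,\cdot)\ge0$, and $w(\cdot,0)$ decreases on $[0,2\lambda-d]$.

Traverse $\partial\Sigma\cup\{\infty\}$ once, starting leftwards from $(x_1,0)$. In both cases we meet all of $\Gamma_-$ before any of $\Gamma_+$. This has the following consequence.

> $(\ast)$ There are no two short rays from $(x_1,0)$ into $\Sigma$ with $w>0$ on the left ray and $w<0$ on the right ray.

Indeed, by Lemma 5 such rays would extend to disjoint curves ending on $\Gamma_+$ and $\Gamma_-$ respectively. The Jordan curve theorem forbids this.

We also note that $w$ vanishes on no disc in $\Sigma$. Let $D^\lambda$ be the mirror image of $D$. Such a disc could be taken either inside both $D$ and $D^\lambda$, or outside both. In the first case the two boundaries would coincide above the disc. In either case $w$ would be harmonic, hence zero, in the half-strip above the disc. This contradicts (9).

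*The case $x_1<c$.* Suppose $f'(x_1)+f'(x_2)=0$, so that $w$ and $\nabla w$ vanish at $(x_1,0)$. We claim that along non-vertical rays
$$w=A\operatorname{Re}(z-x_1)^n+O(|z-x_1|^{n+1}),\qquad A\ne0,\quad n\ge2.$$
If $x_1\ne a$, this holds because $w$ is harmonic near $x_1$ and even in $y$.

Let $x_1=a$. The restrictions of $w$ to the common interior and to the common exterior of $D$ and $D^\lambda$ continue to harmonic functions $w_i$ and $w_e$ near $a$. Let $n$ be the order of vanishing of $w_i$. The two boundaries are then $O(|z-a|^n)$ apart. So their Schwarz functions (the holomorphic functions equal to $\bar z$ on them) differ by $O(|z-a|^n)$. Since $2(F-g)$ is the Schwarz function of $\partial D$, this difference equals $\pm4\partial_z(w_e-w_i)$. Hence $w_e$ and $w_i$ have the same leading term, and the claim follows.

The signs of $w$ on the axis force $n$ to be odd and $A>0$. So $n\geq3$, and the sectors in $\Sigma$, read from the left, have signs $-,+,-,+,\dots$. This contradicts $(\ast)$ and proves (R3).

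*The case $x_1=c=\lambda$.* Now $w$ is harmonic near $(c,0)$ and odd in $x-c$. Its leading term is $-A\operatorname{Re}(c-z)^n$, with $A>0$ and $n\ge3$ odd. If $n\ge5$, the sectors in $\Sigma$ begin $-,+,-$, which contradicts $(\ast)$. So $n=3$, that is, $f'''(c)<0$. Since $c$ is a maximum point, it follows that $f''(c)<0$. This is (R1).

By Lemma 5, the positive sector contains the beginning of a curve in $\{w>0\}$ from $(c,0)$ to $\Gamma_+$. This curve separates $\Gamma_-$ from the half-line $\{x=c,\ y>0\}$. By Lemma 5 again, $w\ge0$ in $\Sigma$ near each point of that half-line. There $w$ is superharmonic, because $D=\{u>0\}$ near $\partial D$. Hopf's lemma gives $2u_x(c,y)=-w_x(c,y)>0$. This completes (R2). ∎

Part 1 of the theorem follows from Lemma 3, (R2) and (10).

## 5. The end of the curve

Dilate so that $b=1$, and extend $h$ by zero. Put $L=1-a$, $H=\max h$ and $A=|D|$. By Lemma 3(a), $D$ contains a disc $B(x_0,H)$ with $x_0$ real, and $D$ lies in the disc with diameter $[a,1]$.

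The function $x^2+h^2$ is convex on all of $\mathbb R$. So every sequence of profiles $h$ has a uniformly convergent subsequence. The same is true after translating and rescaling so that $L=1$.

Since $h$ is nondecreasing on $(0,\frac12)$, we have $\int_Dx^2\ge A/12$. Identity (1), and identity (2) with $n=1$, then give
$$\frac A{4\pi}\le\Omega\le\frac{6A}\pi.\tag{12}$$

**Lemma 8.** *The ratio $H/L$ is bounded away from zero along the curve.*

*Proof.* Comparison with $\frac\gamma2(H^2-y^2)$ gives $0\le u\le H^2/2\le A$ in $D$. Consider
$$\varphi(z')=\frac1L\int_a^1\log\frac{|x-z'|}{|x_0-z'|}\,dx.$$
We have $\varphi\ge-C$ everywhere, and $\varphi\ge\log(L/H)-C$ on $B(x_0,H)$, with $C$ absolute. The integral $\int_{\mathcal D}\varphi$ is at most $2\pi$ times the oscillation of $f-\Omega x^2/2$ on $[a,1]$. By (12) this is $O(A)$. Hence
$$H^2\log(L/H)\le CA.$$

Suppose $H/L\to0$ along a sequence. Then $\max_Du=o(A)$. Pass to a subsequence along which $\pi\Omega/A\to\kappa$ and $1_{\mathcal D}/(2A)$ converges to an even probability measure $\nu$ on $[-1,1]$. By (2), the moments of $\nu$ satisfy
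$$2\kappa\,\nu_{n+1}=\sum_{i+j=n-1}\nu_i\nu_j\qquad(n\ge1).$$
So $\kappa>0$, and the numbers $(2\kappa)^n\nu_{2n}$ are the Catalan numbers. Therefore $\nu$ is a centred semicircle law. Its density is strictly decreasing just to the right of $0$, whereas the densities $h/A$ are nondecreasing on $(0,\frac12)$. This is a contradiction. ∎

**Proof of parts 2 and 3.** Let $s_n\to\infty$, and pass to a subsequence with $a_n\to a$.

*The limit $a=1$ is impossible.* Rescale $D_n$ to $(D_n-a_n)/L_n$, and divide $u_n$ by $L_n^2$. By (12), the rotation and the other patch contribute $O(L_n)$ to the rescaled gradient. So in the limit we obtain a bounded open set whose own logarithmic potential is constant on its boundary. This set is nonempty by Lemma 8.

By Fraenkel's theorem [F, Chapter 4], such a set is a disc. Its diameter is $[0,1]$, because the limit of the rescaled $u_n$ is nonnegative on that segment. Hence $|\mathcal A_n|$ is bounded away from zero. Lemma 1 gives $(\phi_n,\varepsilon_n)\to(\mathrm{id},0)$. The pairs then lie on the local curve, contrary to Proposition 2.

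*The limiting pair.* So $a<1$, and $H_n$ is bounded away from zero. Along a further subsequence, $h_n\to h$ uniformly, $u_n\to u$ in $C^1_{\rm loc}$, $\mu_n\rightharpoonup\mu$, and $\Omega_n\to\Omega$. By (12), $\Omega>0$. The function $u$ vanishes on the boundary of $D=\{|y|<h(x)\}$.

Formulas (4) persist for $y\neq0$. The measure $\mu$ is not concentrated at $0$, because $\int|\xi|\,d\mu=\frac1\pi\int_Dx>0$. So by (4), $\nabla u\neq0$ on $\partial D\setminus\mathbb R$. It follows that $\gamma>0$, since otherwise $u$ would vanish in $D$.

On $[a,1]$ the sets $\{h>0\}$ and $\{f>0\}$ coincide, and by (R2) they form an interval. If $h$ vanished on a subinterval of $(a,1)$, then $\mu$ would have no mass there, and we would have both $f=0$ and $f''\ge\Omega$ on it. So $h>0$ on $(a,1)$.

The limit therefore satisfies (a)–(e): properties (a) and (b) pass to the limit, and (c)–(e) follow from (4) as before. By (e) and (R3),
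$$-f'(1)\ge f'(a)\ge\Omega a.$$

*The gap closes.* If $a>0$, then $\nabla u\ne0$ on all of $\partial D$. By Lemma 1, a subsequence of the pairs stays in some $K_j$. This contradicts Proposition 2. Hence $a=0$, which proves part 2.

*The outer tip is regular.* Since $\Lambda_n$ is increasing,
$$f_n(a_n+1-x)\ge f_n(x)\qquad\text{for }a_n\le x\le\tfrac12(a_n+1).$$
In the limit, $f(1-x)\ge f(x)$ on $[0,\frac12]$ and $f(1)=f(0)=0$. Also $u_x\ge0$ for $0\le x\le\frac12$. Corollary 6 with $\lambda=\frac12$ gives $f'(1)<0$.

Thus $\nabla u\ne0$ on $\partial D\setminus\{0\}$, and this part of the boundary is analytic. ∎

## 6. The corner

We prove part 4, dropping the stars. The argument isolates the logarithmically growing quadratic term, as in [ASW, WZZ].

The function $k=x^2+h^2$ is convex, vanishes at $0$, and is positive afterwards. So it is strictly increasing, and
$$D\cap\{|z|=r\}=\{re^{i\theta}:|\theta|<\Theta(r)\},\qquad 0<r<1,$$
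with $\Theta$ continuous and $0<\Theta<\pi/2$. Since $u(0)=0$,
$$u(z)=\frac\Omega2|z|^2-\frac1{2\pi}\int_D\log|1-z^2/z'^2|\,dA'.$$
The condition $u(re^{i\Theta(r)})=0$ therefore reads
$$M(r)\cos2\Theta(r)+J(r)+\Omega/2=0,\tag{13}$$
where
$$M(r)=\frac1{2\pi}\int_r^1\sin2\Theta(\rho)\,\frac{d\rho}\rho,$$
$$J(r)=-\frac1{2\pi}\int_{D/r}\Big[\log\Big|1-\frac{e^{2i\Theta(r)}}{\zeta^2}\Big|+1_{\{|\zeta|>1\}}\operatorname{Re}\frac{e^{2i\Theta(r)}}{\zeta^2}\Big]dA(\zeta).$$

The integrand in $J$ is a rotation of a fixed function in $L^1(\mathbb C)$, so $J$ is bounded. If $\Theta(r)\to\Theta_0$, then $J(r)$ tends to the corresponding integral over the sector $|\arg\zeta|<\Theta_0$. By Jensen's formula this limit is
$$0\ \text{ for }\Theta_0=0,\qquad-\tfrac18\ \text{ for }\Theta_0=\tfrac\pi4,\qquad-\tfrac14\ \text{ for }\Theta_0=\tfrac\pi2.$$

Suppose $M$ is bounded. Near the origin $r^2\sin2\Theta=2xh(x)$ is nondecreasing, so
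$$M(r)-M(2r)\ge\frac{\log2}{8\pi}\sin2\Theta(r).$$
Hence $\sin2\Theta\to0$, and $\Theta$ tends to $0$ or to $\pi/2$. Then (13) gives $M(0^+)+\Omega/2=0$ or $M(0^+)+\gamma/4=0$. Both are impossible.

So $M\to\infty$. By (13), $\Theta\to\pi/4$, and therefore $M(r)\sim\frac1{2\pi}\log\frac1r$. Using (13) once more,
$$\cos2\Theta(r)=\frac{\pi(1-4\Omega)+o(1)}{4\log(1/r)}.$$
This is the stated expansion of $h(x)/x=\tan\Theta$.

Finally, $k$ is convex and $k/x^2\to2$, so $k'/x\to4$. Hence $h'=(k'/2-x)/h\to1$. This completes the proof of the theorem. ∎
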